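\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\OO{\mathcal O}
\def\Sing{\operatorname{Sing}}
\def\vol{\operatorname{vol}}
\def\kod{\operatorname{kod}}
\def\qed{\hfill$\Box$\bigskip}
\newcommand{\claim}[2]{\par\bigskip\noindent{\bf Claim #1:} {\sl #2}\par\medskip}

\begin{document}
\title{Negative Leaves and the Van de Ven Problem for Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this note we show that the numerical Kodaira dimension and the volume of a
foliation by curves depend only on its topology, in every dimension.

\begin{theorem}
Let $\F$ and $\F'$ be foliations by curves with log canonical singularities on
complex projective manifolds $X$ and $X'$. If they are topologically conjugate,
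then
$$\nu(K_\F)=\nu(K_{\F'})\quad\text{and}\quad\vol(K_\F)=\vol(K_{\F'}).$$
In particular, $\F$ is of general type if and only if $\F'$ is.
\end{theorem}

Here $\F$ is given by a line bundle $T_\F=K_\F^*$ and a map $T_\F\to T_X$ whose
zero set $\Sing\F$ has codimension at least two. It is {\sl log canonical} if a
local generator has non-nilpotent linear part at each singular point. This
includes all canonical singularities [MP]. A {\sl conjugacy} is a homeomorphism
which maps the singular set onto the singular set and leaves onto leaves; it need
not preserve any orientation. Finally, $\nu$ is Nakayama's numerical dimension
$\kappa_\sigma$ [N], with value $-\infty$ on classes which are not
pseudoeffective.

The Kodaira dimension of a complex surface is a differentiable invariant, as Van
de Ven conjectured [FQ]. It is not a topological invariant, and for threefolds it
is not even a differentiable one [R]. For foliations, the known topological
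invariants include local indices [CLS] and the class $c_1(K_\F)$ [G]. For reduced
foliations on surfaces, the Kodaira dimension [B2] and the large plurigenera [CF]
are invariant under deformations. I know of no earlier statement of the
topological invariance of $\nu$ or of the volume.

The powers of $c_1(K_\F)$ compute these two numbers only on a model where $K_\F$
is nef. McQuillan [M2] constructed such models by flipping extremal rays; see
[CMS] for their uniqueness. A homeomorphism has no reason to respect extremal
rays. We therefore give a topological condition under which McQuillan's flip
exists, possibly as a non-projective space, and prove that conjugacies extend
across it. The local model of the flip is his. Since our hypothesis is different,
we derive it directly.

On surfaces, the classification of McQuillan and Brunella then gives the exact
analogue of Van de Ven's statement, for homeomorphisms:

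\begin{corollary}
The Kodaira dimension of a reduced foliation on a smooth projective surface is a
topological invariant.
\end{corollary}

In dimension $n\geq3$ we do not prove the invariance of the Iitaka dimension of
$K_\F$ when $0\le\nu<n$. It can be smaller than $\nu$, because abundance fails for
foliations.

\bigskip\noindent
{\bf Proof:} (of the Theorem) We need a class of spaces which is stable under
flips. A {\sl model} is a compact connected normal complex space $Y$ of dimension
$n$ with a foliation by curves $\G$, such that:
\begin{itemize}
\item[(a)] $Y$ is smooth along $\Sing\G$, and $\G$ is log canonical there.
\item[(b)] Every other point has a neighbourhood $(\Delta\times\Theta)/\mu_r$,
$r\geq1$, called a {\sl box}. Here $\Delta$ is a disc, $\Theta$ is a polydisc,
$\mu_r$ acts linearly and faithfully on each factor, and the plaques are the images
of the discs $\Delta\times\{\theta\}$.
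\item[(c)] There is a modification $\pi:W\to Y$ by a projective manifold which is
an isomorphism over a Zariski open set $U$, where $U$ contains $\Sing\G$ and meets
every leaf.
\end{itemize}
The given foliations are models. By (b), the orbifold points of $Y$ have
codimension at least two. The leaves are orbifold Riemann surfaces, and the
holonomy around a point of order $r$ has order exactly $r$. We write $K$ for the
$\Q$-line bundle $K_\G$, and define its numerical dimension and volume to be those
of $\pi^*K$.

An {\sl invariant curve} is an irreducible compact curve which lies in $\Sing\G$
or is the closure of a leaf. Curves in $\Sing\G$ have non-negative $K$-degree. To
see this, note that the coefficients of the characteristic polynomial of the
linear part are sections of positive powers of $K$ on $\Sing\G$, without common
zero. We call a leaf $L$ {\sl negative} if its closure $\bar L$ is a curve with
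$K\cdot\bar L<0$.

Fix a very ample divisor $A$ on $W$ and put $H=\pi_*A$. This divisor is
$\Q$-Cartier, and $\pi^*H-A$ is effective and exceptional. By (c), every invariant
curve $C$ has a strict transform $\hat C\subset W$, and
\begin{equation}\label{H}
H\cdot C\geq A\cdot\hat C\geq1 .
\end{equation}

\claim{1}{Let $h:Y\to Y'$ be a conjugacy of models. Then $h^*c_1(K')=\pm c_1(K)$
in $H^2(Y,\Q)$, and $h$ maps negative leaves to negative leaves.}

Remove from $Y$ the set $\Sing\G$, the orbifold points, and the preimages of the
orbifold points of $Y'$, and call the rest $Y^\circ$. We have removed a closed set
of dimension at most $2n-4$ from a rational homology $2n$-manifold. So $Y^\circ$
is connected, and $H^2(Y,\Q)\to H^2(Y^\circ,\Q)$ is injective.

Plaques are the path components of the intersections of leaves with a box. Hence
$h$ maps small plaques into plaques, and over $Y^\circ$ it identifies the leafwise
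tangent microbundles. It multiplies their orientation by a constant sign
$\varepsilon$. Comparing Euler classes gives $h^*c_1(K')=\varepsilon c_1(K)$.

If $\bar L$ is a curve, then $h(L)$ is a properly embedded leaf in the complement
of a finite set. Its closure is a curve by the Remmert--Stein theorem, with class
$\varepsilon h_*[\bar L]$. The two curves therefore have the same canonical degree.

\claim{2}{If a model has no negative leaf, then $K\cdot C\geq0$ for every curve
$C\subset Y$.}

This is a form of the cone theorem of Bogomolov and McQuillan [BM]. As $Y$ may not
be projective, we give a version of their argument which uses Wronskians.

Suppose that $K\cdot C<0$ for an irreducible curve $C$, and let $\tilde C$ be its
normalization. Let $\Sigma$ be $Y$, or a subvariety of $\tilde C\times Y$ which is
invariant under $\G$ acting on the second factor. Let $M$ be a line bundle on
$\Sigma$, and let $\Gamma\subset\Sigma$ be an irreducible curve with
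$K\cdot\Gamma<0$. Assume that $\rho\geq1$ sections $\sigma_1,\dots,\sigma_\rho$ of
$M$ are linearly independent on the plaque through some point of $\Gamma$. Then
\begin{equation}\label{W}
(\rho-1)(-K\cdot\Gamma)\leq2\,M\cdot\Gamma .
\end{equation}
To prove this, choose in an orbifold chart a generator $v$ of $\G$ and a
trivialization of $M$. Restrict the vectors
$u_k=(v^k\sigma_1,\dots,v^k\sigma_\rho)$, $k\geq0$, to $\Gamma$. The generic rank
of $u_0,\dots,u_k$ jumps at exactly $\rho$ indices $k_1<\dots<k_\rho$. A change of
generator or trivialization acts triangularly on the $u_k$. So
$\det(u_{k_1},\dots,u_{k_\rho})$ is a non-zero holomorphic section of the orbifold
bundle $M^\rho\otimes K^{\sum k_i}$ on the normalization of $\Gamma$. Since
$\sum k_i\geq\rho(\rho-1)/2$, this gives (\ref{W}).

Apply (\ref{W}) first to $\Sigma=Y$, $\Gamma=C$ and the sections of $mH$ coming
from $H^0(W,mA)$, for large divisible $m$. The Zariski closure in $W$ of any leaf
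meeting $C$ then has a Hilbert function bounded by one fixed linear function. So
these closures are curves of bounded degree. They form an algebraic family, which
sweeps out an invariant surface $\Sigma\subset\tilde C\times Y$ containing the
graph of $\tilde C\to Y$.

The fibres of $\Sigma\to\tilde C$ consist of invariant curves, so $H$ is
relatively ample by (\ref{H}). Adding a multiple of a fibre to $H$, we obtain an
ample class $D$ on $\Sigma$. The infimum $\lambda$ of the numbers $t\geq0$ for
which $K+tD$ is nef on $\Sigma$ is positive. Choose rational numbers
$0<\lambda_1<\lambda<\lambda_2$. Then $M=K+\lambda_2D$ is ample, and there is an
irreducible curve $\Gamma$ with $(K+\lambda_1D)\cdot\Gamma<0$.

Let $\Phi\subset\Sigma$ be the closure of a leaf meeting $\Gamma$. This leaf is
not negative, so $M\cdot\Phi\geq\lambda_2$. Applied to large multiples of $M$,
inequality (\ref{W}) gives the middle step in
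$$\lambda_2\lambda_1\,D\cdot\Gamma\leq(M\cdot\Phi)(-K\cdot\Gamma)
\leq2\,M\cdot\Gamma\leq2(\lambda_2-\lambda_1)\,D\cdot\Gamma .$$
For $\lambda_1,\lambda_2$ close to $\lambda$ this is impossible, and Claim 2 follows.

\bigskip
Call a model {\sl covered} if the union of its negative leaves has an interior
point. Then $\pi^*K$ is negative on a covering family of curves, so
$\nu(K)=-\infty$ and $\vol(K)=0$. By Claim 1, being covered is preserved by
conjugacies. {\sl In Claims 3 to 6 we assume that $Y$ is not covered.}

Let $L$ be a negative leaf. A generator of $\G$ lifts to the normalization of
$\bar L$, and vanishes to some order $e_i\geq1$ at each point over $\Sing\G$. If
$\chi$ is the orbifold Euler characteristic of the normalization, then
$$K\cdot\bar L=-\chi+\sum e_i .$$
If $L$ were compact, it would have $\chi>0$, hence finite holonomy. By Reeb
stability all nearby leaves would be negative, which we have excluded. So
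$\chi>\sum e_i\geq1$. This forces $L$ to be a plane with at most one orbifold
point, of order $r\geq1$ say. Its single end converges to a point $p\in\Sing\G$,
with $e_1=1$, and $K\cdot\bar L=-1/r$. We say that $L$ {\sl ends at} $p$.

\claim{3}{If a negative leaf $L$ ends at $p$, then there are coordinates $(x,y,z)$
at $p$ in which $\G$ is generated by
$$\sum a_ix_i\frac\partial{\partial x_i}-\sum b_jy_j\frac\partial{\partial y_j},$$
and the end of $L$ lies in $\{y=z=0\}$. The $a_i,b_j$ are positive integers with
greatest common divisor $1$.}

For $n=2$ this goes back to Mattei and Moussu [MM]. Scale a generator $v$ so that
it lifts to $t\,\partial/\partial t$ on the normalized branch of $\bar L$ at $p$.
Let $\varphi_\tau$ be its flow, defined near $p$ for $\tau$ in a large disc. In
local coordinates,
$$\varphi_\tau(u)-u=R(u,\tau)\,v(u),\qquad
R(u,\tau)=\int_0^\tau D\varphi_t(u)\,dt .$$
Since $R/\tau$ tends uniformly to the identity as $\tau\to0$, the non-zero periods
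of non-singular points near $p$ are bounded away from $0$. Each such point
therefore has at most one period close to $2\pi ir$.

Consider the closure $S$ of
$\{(u,\tau):u\notin\Sing\G,\ \varphi_\tau(u)=u\}$ near $(p,2\pi ir)$. It is an
analytic set. For $u_0\neq p$ on the branch, the loop $\varphi_{it}(u_0)$,
$0\leq t\leq2\pi r$, is null-homotopic in the orbifold $L$, so its holonomy is
trivial. Thus all points near $u_0$ have a period near $2\pi ir$, and $S$ has an
$n$-dimensional component $S_0$ at $(p,2\pi ir)$.

Now $\det R$ vanishes on $S$, whereas $\det R(p,\cdot)$ has isolated zeros. So
$S_0\to(Y,p)$ is finite. It is generically injective, hence $S_0$ is the graph of
a holomorphic function $\tau(u)$. By uniqueness, $\tau$ is constant on local
orbits. The flow of $(\tau/2\pi i)\,v$ thus has period $2\pi i$, and defines a
circle action fixing $p$. Averaging linearizes this action. Dividing the weights
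by their greatest common divisor gives Claim 3.

\bigskip
We next describe the leaves near $L$. Let $\C^*$ act on $\C^n$ with weights
$(a,-b,0)$, and on an additional coordinate $s$ with weight $1$. Consider the
orbifold $\Lambda=\{x\neq0\}/\C^*$ and the $\PP^1$-bundle
$$Q=(\{x\neq0\}\times\PP^1_s)/\C^*\longrightarrow\Lambda .$$
We identify $(x,y,z)$ with $[x,y,z,1]$. Put $\|x\|=\max|x_i|^{1/a_i}$, and rescale
so that our chart contains $\{\|x\|\leq2\}$ for small $y,z$.

The end of $L$ defines a point $\ell_0\in\Lambda$. Its stabilizer acts faithfully
on a slice, and is generated by the holonomy around the end. So it has order $r$.
Each orbit $\ell$ near $\ell_0$ cuts an annulus out of $\{1/2<\|x\|<2\}$. Over an
orbifold chart of $\Lambda$, we parametrize these annuli by the $\C^*$-action.
Removing the part $\|x\|\leq1/2$ of its end from $L$ leaves a disc modulo $\mu_r$.
By Reeb stability, the annuli are therefore the boundary collars of a holomorphic
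family of discs in the leaves.

Glue these discs along the annuli to the discs $\{\|x\|<2|s|\}$ of $Q$. We obtain
an orbifold $\PP^1$-bundle $\mathcal P$ over a neighbourhood of $\ell_0$, which
agrees with $Q$ near the section $s=\infty$. The discs are determined by their
collars, so the bundles attached to different negative leaves ending at $p$ agree
on overlaps.

The fibres of $\mathcal P$ over $\{y=0\}$ map to closures of leaves, the point
$s=\infty$ going to $(0,0,z)$. These maps are homotopic. Put
$$\delta(L)=\frac{H\cdot\bar L}{-K\cdot\bar L}=r\,H\cdot\bar L .$$
We have shown:
\begin{itemize}
\item[(i)] All orbits in $\{y=0\}$ near $\ell_0$ are ends of negative leaves, with
the same value of $\delta$. In particular there is at least one coordinate $y_j$,
since $Y$ is not covered.
\end{itemize}
An invariant branch at $p$ which is not in $\Sing\G$ is an orbit in $\{y=z=0\}$ or
in $\{x=z=0\}$. We call these {\sl $x$-orbits} and {\sl $y$-orbits}.
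\begin{itemize}
\item[(ii)] No $y$-orbit lies in a negative leaf.
\end{itemize}
For if one did, the orbits passing close to both it and $\ell_0$ would be capped
by discs at both ends. They would lie in leaves covered by $\PP^1$, and these
leaves would be compact and negative.

\claim{4}{If there is a negative leaf, then some connected component $Z$ of
$\Sing\G$ has the following property:
\begin{itemize}
\item[$(*)$] Every point of $Z$ is the end of a negative leaf, and the union $B$
of the closures of the negative leaves ending on $Z$ is compact.
\end{itemize}}

The values of $\delta$ are positive and have bounded denominators. Let $\delta_0$
be the least one, and let $\mathcal N$ be the union of the closures of the
negative leaves with $\delta=\delta_0$. By (\ref{H}), every invariant curve $C$
satisfies $(H+\delta_0K)\cdot C\geq0$, with equality exactly for these closures.

Take a sequence of such closures. Their strict transforms have degree at most
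$\delta_0$, so a subsequence converges to a connected cycle on $W$. Its image in
$Y$ is a non-zero connected cycle of invariant curves, on which $H+\delta_0K$ has
degree zero. All its components are therefore closures of negative leaves with
$\delta=\delta_0$. By connectedness they all end at the same point. In particular
$\mathcal N$ is compact.

Choose a component $Z$ which meets $\mathcal N$. Then $Z\cap\mathcal N$ is closed,
and it is open in $Z$ by (i). Hence $Z\subset\mathcal N$. For $p\in Z$, the
$x$-orbits form a weighted projective space $\PP(a)$. Those in $\mathcal N$ form a
non-empty open and closed subset of it. Together with (ii), this shows that every
negative leaf ending on $Z$ lies in $\mathcal N$. The preceding paragraph now shows
that $B$ is compact.

\bigskip
To describe $Y$ near $B$, consider the quotients of $\C^{n+1}$
$$M_+=\{(x,s)\neq0\}/\C^*,\qquad M_0=\C^{n+1}/\!/\C^*,\qquad
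M_-=\{y\neq0\}/\C^* .$$
We foliate $M_\pm$ by $\partial/\partial s$.

\claim{5}{Let $Z$ be any component satisfying $(*)$. For $p\in Z$, let $B_p$ be
the union of the closures of the negative leaves ending at $p$. Then a
neighbourhood of $B_p$ in $Y$ is isomorphic, as a foliated space, to a
neighbourhood of $\{y=z=0\}$ in $M_+$.}

The $x$-orbits at $p$ which lie in $B$ form a non-empty subset of $\PP(a)$. It is
open by (i) and closed by $(*)$. So $\mathcal P$ is defined near all of
$\PP(a)\subset\Lambda$. This set is the fibre over the origin of the projective
morphism $\Lambda\to\C^n/\!/\C^*$. Hence $\mathcal P$ is defined over the preimage
$\Lambda_0$ of a small Stein neighbourhood of the origin.

Locally on $\Lambda_0$, there is an affine fibre coordinate $s'$ of weight $1$ on
$\mathcal P$, with $s'/s=1$ along $s=\infty$. It is unique up to adding a section
of $\OO(1)$, the sheaf of functions of weight $1$. The higher \v Cech cohomology
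of the covering $\{x_i\neq0\}$ is spanned by monomials in which all the $x_i$ have
negative exponents. These monomials have negative weight. Therefore
$H^1(\Lambda_0,\OO(1))=0$, and $s'$ can be chosen globally.

The function $g=s'/s$ is holomorphic on $\{x\neq0\}$ near $p$, and tends to $1$ as
$x\to0$. So it extends holomorphically, and $(x,y,z)\mapsto[x,y,z,g]$ is a local
isomorphism from $(Y,p)$ to $M_+$. Its inverse agrees with the map to $Y$ given by
the coordinate $s'$ on $\mathcal P$. Together they define a foliated local
isomorphism from a neighbourhood of $\{y=z=0\}\subset M_+$ to $Y$. It maps this
compact set bijectively onto $B_p$, because a negative leaf has only one end. It
is thus an embedding on a smaller neighbourhood, as required.

\bigskip
We can now define the flip of a component $Z$ satisfying $(*)$. The sets $B_p$ are
pairwise disjoint, and by Claim 5 they form a proper family over $Z$. Near $B_p$
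we therefore have $B=\{y=0\}$. The local contractions $M_+\to M_0$ are Remmert
reductions, so they glue to a contraction $f:Y\to Y_0$ of $B$ onto $Z$. Put
$$Y^+=\operatorname{Proj}_{Y_0}\bigoplus_{m\geq0}f_*\OO_Y(mK).$$
The sections of $mK$ on $M_+$ are the functions of weight $-m$ on $\C^{n+1}$.
Hence $Y^+\to Y_0$ is locally $M_-\to M_0$. So
$Y\setminus B=Y^+\setminus B^+$, where $B^+$ is locally $\{x=0,\ s=0\}$. The set
$B^+$ has codimension at least two and meets the leaves in discrete sets. The
induced foliation $\G^+$ is non-singular along $B^+$.

The stabilizers on $M_-$ act faithfully on $s$. They also act faithfully on a
transversal, because the $a_i,b_j$ have no common divisor. This gives (b). For
(c), take $U\setminus B$ and resolve the map from $W$ to $Y^+$ by blow-ups outside
this set. Thus $(Y^+,\G^+)$ is a model, and $\Sing\G^+=\Sing\G\setminus Z$.

For divisible $m$, the sections $y_j^{m/b_j}$ generate $mK^+$ on $M_-$ and are
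holomorphic on $M_+$. On a common projective resolution, the pull-back of $K$ is
therefore the pull-back of $K^+$ plus an effective divisor which is exceptional
over $Y^+$. It follows that
\begin{equation}\label{flip}
\nu(K)=\nu(K^+),\qquad\vol(K)=\vol(K^+).
\end{equation}

\claim{6}{Let $h:Y\to Y'$ be a conjugacy of models, and let $Z$ satisfy $(*)$.
Then $h(Z)$ satisfies $(*)$, and the restriction of $h$ to $Y\setminus B$ extends
to a conjugacy $Y^+\to Y'^+$.}

The first assertion follows from Claim 1, and so does $h(B)=B'$. For the second,
we use that the points of $B^+$ fill punctures of leaves in a way which the
neighbouring leaves determine. This is the idea behind Brunella's vanishing
ends [B4].

Let $b=[0,y,z,0]\in B^+$. In $Y$, the punctured plaque through $b$ is a $y$-orbit
converging to $p=(0,0,z)$. Its image under $h$ is an invariant branch at $h(p)$,
by the Remmert--Stein theorem. This branch is not in $B'$, so it is a $y$-orbit
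again. In $Y'^+$ it is the punctured plaque through a point $b'\in B'^+$. We show
that $h(u)\to b'$ as $u\to b$ outside $B^+$.

Let $N'$ be an arbitrarily small box around $b'$. Choose a box
$(\Delta\times\Theta)/\mu_r$ around $b$, with $\Delta$ closed. Take $\Delta$ so
small that $h$ maps the punctured central plaque into $N'$. After shrinking
$\Theta$, every loop $\gamma_\theta=h(\partial\Delta\times\{\theta\})$ lies in
$N'$, hence in a single plaque of $N'$.

The union of the leaves of $Y'^+$ which meet $B'^+$ or an orbifold point is
meagre, since these sets have codimension at least two. So for a dense set of
$\theta$ the following holds: the disc $\Delta\times\{\theta\}$ embeds in
$Y^+\setminus B^+$, and its image under $h$ lies in a leaf $L'$ which avoids
$B'^+$ and the orbifold points.

The Jordan curve $\gamma_\theta$ then bounds two discs in $L'$, namely
$h(\Delta\times\{\theta\})$ and a disc in a plaque of $N'$. If they were
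different, $L'$ would be a sphere. It would be a compact negative leaf of $Y'$,
although $Y'$ is not covered. So $h(\Delta\times\{\theta\})\subset N'$. By
continuity, $h$ maps the complement of $B^+$ in our box into the closure of $N'$.

Hence $h$ extends continuously over $B^+$. The same holds for $h^{-1}$, and the
two extensions are inverse to each other by density. They map leaves to leaves by
construction. This establishes Claim 6.

\bigskip
Now start with the given conjugacy $X\to X'$. As long as the two models are not
covered and have negative leaves, Claims 4 and 6 replace them by conjugate flips.
By (\ref{flip}) this changes neither $\nu$ nor the volume, on either side. Each
step removes a connected component of the singular set, so the process stops at a
pair of conjugate models $Y,Y'$.

If they are covered, both have $\nu=-\infty$ and volume zero. Otherwise they have
no negative leaves, and $\pi^*K$ and $\pi'^*K'$ are nef by Claim 2. Since $Y$ is a
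rational homology manifold, $\pi^*$ is injective on rational cohomology. The usual
formulas for nef classes [N] then read
$$\nu(K)=\max\{k:\ c_1(K)^k\neq0\ \text{in}\ H^{2k}(Y,\Q)\},\qquad
\vol(K)=|c_1(K)^n|,$$
and likewise for $Y'$. By Claim 1 the right hand sides agree for $Y$ and $Y'$.
\qed

\noindent
{\bf Proof:} (of the Corollary) Reduced singularities are log canonical. We use
two facts from the classification [M1], [B1], [B3]:
\begin{itemize}
\item One has $\kod\F=\nu(K_\F)$, unless $\F$ is birational to a Hilbert modular
foliation, that is, to one of the two tautological foliations on an irreducible
finite volume quotient of the bidisc. In that case $\nu=1$ and $\kod=-\infty$.
\item If $\kod\F=1$, then up to birational equivalence $\F$ is a fibration, or is
transverse to the general fibre of a rational or elliptic fibration.
\end{itemize}
By the Theorem, it remains to exclude a conjugacy $h$ between a foliation $\F$
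with $\kod\F=1$ and a Hilbert modular foliation $\F'$. The latter has only
finitely many algebraic leaves, so $\F$ is not a fibration.

On surfaces our flips are contractions. The pull-backs $P,P'$ of the canonical
classes of the final models are the positive parts of $K_\F,K_{\F'}$, and
$h^*P'=\varepsilon P$ by Claims 1 and 6. The numbers $P\cdot K_X$ and
$P'\cdot K_{X'}$ do not change under blow-ups.

If $F$ is the transverse fibre, then $K_\F\cdot F=0$, and so $P\cdot F=0$. By the
Hodge index theorem $P$ is numerically a positive multiple of $F$. Therefore
$P\cdot K_X\leq0$. On a bidisc quotient, the canonical class is the sum of the
positive parts $P',P''$ of the two tautological foliations. The class $P'$ has
degree zero on the curves over the cusps and the quotient points. Hence
$P'\cdot K_{X'}=P'\cdot P''>0$.

But these two numbers are equal. We have $K_X=K_\F-N_\F$, where $N_\F$ is the
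normal bundle, and $P\cdot K_\F=P^2=0$. So $P\cdot K_X=-P\cdot N_\F$. Let $\eta$
be the sign by which $h$ multiplies the transverse orientation. The argument of
Claim 1, applied to the normal microbundle, gives
$h^*c_1(N_{\F'})=\eta\,c_1(N_\F)$. Since $h$ has degree $\varepsilon\eta$, we
obtain $P'\cdot N_{\F'}=P\cdot N_\F$, a contradiction.
\qed

\bigskip
\parindent0cm
\parskip5pt
\centerline{\Large\bf Bibliography}
\medskip

[BM] Bogomolov, F., McQuillan, M.: {\it Rational curves on foliated varieties},
in: Foliation Theory in Algebraic Geometry, Simons Symposia, Springer (2016)

[B1] Brunella, M.: {\it Birational geometry of foliations}, IMPA Monographs 1,
Springer (2015)

[B2] Brunella, M.: {\it Invariance par d\'eformations de la dimension de Kodaira
d'un feuilletage sur une surface}, in: Essays on Geometry and Related Topics,
Monogr. Enseign. Math. 38 (2001)

[B3] Brunella, M.: {\it Foliations on complex projective surfaces},
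arXiv:math/0212082

[B4] Brunella, M.: {\it Uniformisation of foliations by curves}, arXiv:0802.4432

[CLS] Camacho, C., Lins Neto, A., Sad, P.: {\it Topological invariants and
equidesingularization for holomorphic vector fields}, J. Differential Geom. 20
(1984)

[CF] Cascini, P., Floris, E.: {\it On invariance of plurigenera for foliations on
surfaces}, arXiv:1502.00817

[CMS] Cascini, P., Mascharak, R., Spicer, C.: {\it Foliated minimal models and
flops}, arXiv:2608.09663

[FQ] Friedman, R., Qin, Z.: {\it On complex surfaces diffeomorphic to rational
surfaces}, Invent. Math. 120 (1995)

[G] G\'omez-Mont, X.: {\it Universal families of foliations by curves},
Ast\'erisque 150--151 (1987)

[MM] Mattei, J.-F., Moussu, R.: {\it Holonomie et int\'egrales premi\`eres}, Ann.
Sci. \'Ecole Norm. Sup. 13 (1980)

[M1] McQuillan, M.: {\it Canonical models of foliations}, Pure Appl. Math. Q. 4
(2008)

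[M2] McQuillan, M.: {\it Semi-stable reduction of foliations}, IH\'ES preprint
(2005)

[MP] McQuillan, M., Panazzolo, D.: {\it Almost \'etale resolution of foliations},
J. Differential Geom. 95 (2013)

[N] Nakayama, N.: {\it Zariski-decomposition and abundance}, MSJ Memoirs 14 (2004)

[R] R\u asdeaconu, R.: {\it The Kodaira dimension of diffeomorphic K\"ahler
3-folds}, arXiv:math/0411139

\end{document}
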